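\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{fullpage}
\usepackage{enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}[1]{|#1|_{\T}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Pure Products and the Cohomology of Graded Lie Algebras}
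\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Dixmier showed that a nilpotent Lie algebra of dimension $n$ has
  total Betti number at least $2n$. We prove that if the Lie algebra
  admits a positive grading, its total Betti number is at least
  $\exp\bigl((\log n)^{4/3-o(1)}\bigr)$. This follows from a lower
  bound of the same form for the products
  $(1-z^{a_1})\dots(1-z^{a_n})$ of Erd\H{o}s and Szekeres: their norm
  grows faster than any power of $n$, uniformly in the exponents.
\end{abstract}

\maketitle

\section{Introduction}

The cohomology of a Lie algebra $L$ of dimension $n$ is computed by
its Chevalley-Eilenberg complex
\begin{equation*}
  0 \to \Lambda^0L^\vee \to \Lambda^1L^\vee \to \dots \to
  \Lambda^nL^\vee \to 0 .
\end{equation*}
The \textbf{total Betti number} $b(L)=\sum_i\dim H^i(L)$ is therefore
at most $2^n$. In this paper, we ask how small it can be when $L$ is
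nilpotent.

Dixmier~\cite{Dixmier} proved that $\dim H^i(L)\ge2$ for $0<i<n$, and
hence that $b(L)\ge2n$. Lupton~\cite{Lupton} extended this inequality
to a class of rationally elliptic spaces, and asked for general
conditions under which it can be substantially strengthened. We show
that for Lie algebras, the existence of a positive grading is such a
condition.

A \textbf{positive grading} of $L$ is a decomposition
$L=\bigoplus_{a\ge1}L_a$ such that $[L_a,L_b]\subset L_{a+b}$. We call
the integer $a$ the \textbf{weight}. We do not assume that $L$ is
generated by $L_1$, and we place no bound on the weights or on the
nilpotency class. The Chevalley-Eilenberg differential preserves
weight, and taking the Euler characteristic in each weight gives
\begin{equation}
  \label{Euler}
  \sum_{i,w} (-1)^i \dim H^i(L)_w \, z^w
  = \prod_{a\ge1} (1-z^a)^{\dim L_a} .
\end{equation}

The \textbf{length} $\len(f)$ of a polynomial $f$ is the sum of the
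absolute values of its coefficients. A \textbf{pure product} with $n$
factors is a polynomial
\begin{equation*}
  f(z) = (1-z^{a_1}) \dots (1-z^{a_n}) ,
\end{equation*}
where the $a_i$ are positive integers, not necessarily distinct. By
\eqref{Euler}, the total Betti number of a positively graded Lie
algebra is at least the length of a pure product with $\dim L$
factors. This observation is due to Deninger and Singhof~\cite{DS}.

\begin{example}
  The three-dimensional Heisenberg algebra has weights $1$, $1$ and
  $2$. The pure product
  \begin{equation*}
    (1-z)^2(1-z^2) = 1 - 2z + 2z^3 - z^4
  \end{equation*}
  has length $6$. Here, the bounds of Dixmier and of Deninger and
  Singhof are both attained.
\end{example}

\begin{example}
  The complex Lie algebra of strictly upper triangular $r\times r$
  matrices has dimension $n=\binom r2$, and by Kostant's
  theorem~\cite{Kostant}, its total Betti number is
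  $r!=\exp(O(\sqrt n\log n))$. Thus, there is no lower bound for
  $b(L)$ which is exponential in $n$.
\end{example}

The problem of finding the smallest pure products was posed by
Erd\H{o}s and Szekeres~\cite{ES}, who measured size by the maximum on
the unit circle. Since $f$ has integer coefficients, Parseval's
formula shows that
\begin{equation}
  \label{Parseval}
  \max_{|z|=1} |f(z)| \le \len(f) \le \max_{|z|=1} |f(z)|^2 .
\end{equation}
They proved that the maximum is at least $\sqrt{2n}$, by an argument
which gives $\len(f)\ge2n$. Maltby~\cite{Maltby} showed that the
length $2n$ is not attained for certain small $n$, and
Tang~\cite{Tang} improved the bound for the maximum to $2\sqrt n$. We
know of no earlier lower bound of a larger order of magnitude which
holds for all choices of exponents. In the other direction, following
work of Atkinson~\cite{Atkinson}, Odlyzko~\cite{Odlyzko} and others,
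Belov and Konyagin~\cite{BK} constructed pure products of length
$\exp(O((\log n)^4))$.

Our main result is expressed in terms of the function
\begin{equation*}
  E(n) = \exp\left( \frac{(\log n)^{4/3}}{(\log\log n)^{27}} \right) ,
\end{equation*}
which is increasing for large $n$, and grows faster than any power of
$n$.

\begin{theorem}
  \label{Lie}
  There is an integer $n_0$ such that $b(L)\ge E(n)$ for every
  positively graded Lie algebra $L$ of dimension $n\ge n_0$, over any
  field.
\end{theorem}

By \eqref{Euler}, this is a consequence of the following theorem, in
which we also allow factors in the denominator.

\begin{theorem}
  \label{main}
  There is an integer $n_0$ with the following property. Let $A$ be a
  finite set of positive integers, and let $d_a$, $a\in A$, be nonzero
  integers such that
  \begin{equation*}
    f(z) = \prod_{a\in A} (1-z^a)^{d_a}
  \end{equation*}
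  is a polynomial. If $n=\sum_a|d_a|$ is at least $n_0$, then
  $\len(f)\ge E(n)$.
\end{theorem}

In particular, by \eqref{Parseval}, the minimum in the problem of
Erd\H{o}s and Szekeres grows faster than any power of $n$. It also
follows that the solutions of the Prouhet-Tarry-Escott problem
obtained by expanding pure products (see \cite{BI}) have size
superpolynomial in their degree.

The grading is essential to our proof: we do not settle the question
for nilpotent Lie algebras with no positive grading. Nor do we
determine the best exponent in Theorem~\ref{main}, which lies between
$4/3$ and $4$.

The proof is an estimate from below for the $L^1$-norm of $\log|f|$ on
the unit circle. This function is a sum, with weights $1/k$, of the
dilates $D(k\theta)$ of a trigonometric polynomial $D$ with integer
coefficients. By Littlewood's conjecture, proved by Konyagin
\cite{Konyagin} and by McGehee, Pigno and Smith~\cite{MPS}, one expects
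$D$ to contribute about $\log n$ to this norm, which is just short of
what we need. We show that either $D$ contributes much more than this,
or the contributions of many of its dilates may be added together.

In Section~2, we sieve the series for $\log|f|$, in the manner of
Bourgain~\cite{Bourgain} and Bourgain and Chang~\cite{BC}, and reduce
to the case where the exponents are not too large. This reduction is
adapted from Bedert's work on sum-free sets~\cite{Bedert}.

In Section~3, we use a theorem of Sanders~\cite{Sanders} to locate the
peaks of certain pieces of $D$ in a union of very short arcs. In
Section~4, we give a variant of the test function of McGehee, Pigno
and Smith.

In Section~5, we add up dilates of this test function, and prove
Theorem~\ref{main}. In Section~6, we extend Theorem~\ref{Lie} to
Sullivan algebras with positive weights, and obtain a case of Hilali's
conjecture.

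\section{The logarithm of a pure product}

Let $\T=\mathbb{R}/\Z$, with its measure of total mass $1$. Write
$e(\theta)=e^{2\pi i\theta}$, and let $\dist{\theta}$ be the distance
from $\theta$ to the nearest integer. The \textbf{spectrum} of a
function $F$ on $\T$ is the set of integers $r$ such that
$\widehat F(r)\ne0$. Let
\begin{equation*}
  \langle F,G\rangle = \int_\T F(\theta)G(\theta)\,d\theta ,
  \qquad (T_kF)(\theta) = F(k\theta) .
\end{equation*}
For $k\ge1$, the operator $T_k$ preserves all $L^p$-norms. The letter
$\ell$ always denotes a prime.

Fix $f$ as in Theorem~\ref{main}, and set
\begin{equation*}
  M = \log\len(f) , \qquad \lambda = \log n , \qquad
  \mu = \log\log n .
\end{equation*}
Throughout, $n$ is sufficiently large, the constants implied by $O(-)$
and $\ll$ are absolute, and $o(1)$ denotes a quantity tending to $0$
as $n\to\infty$, uniformly in all other data. Since $f$ is a
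nonconstant integer polynomial with $f(0)=1$, we have $M\ge\log2$. We
will prove that
\begin{equation}
  \label{goal}
  M \gg \lambda^{4/3}\mu^{-26} ,
\end{equation}
which implies the theorem. In doing so, we may assume that
$M\le\lambda^2$.

Define real functions on $\T$ by
\begin{equation*}
  D(\theta) = \sum_{a\in A} d_a \bigl( e(a\theta)+e(-a\theta) \bigr) ,
  \qquad U(\theta) = -2\log|f(e(\theta))| .
\end{equation*}
The Fourier series of $\log|1-e(\theta)|$ gives the expansion
$U=\sum_{k\ge1}k^{-1}T_kD$ in $L^2(\T)$. Since $U$ has mean zero and
$U\ge-2M$, we see that $\|U\|_1\le4M$. If the spectrum of $F$ consists
of positive integers, then
\begin{equation}
  \label{pairing}
  \langle F,T_kD\rangle = \sum_{a\in A} d_a \, \widehat F(ka) .
\end{equation}

Given a set $\CP$ of primes not exceeding $n$, let $\N(\CP)$ be the
set of positive integers all of whose prime factors lie in $\CP$. By
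Mertens's theorem,
\begin{equation}
  \label{Mertens}
  \sum_{k\in\N(\CP)} \frac1k \ll \lambda .
\end{equation}

\begin{lemma}
  \label{sieve}
  The function $U_\CP=\sum_{k\in\N(\CP)}k^{-1}T_kD$ satisfies
  \begin{equation*}
    \|U_\CP\|_1 \ll M\lambda \prod_{\ell\in\CP}
    \Bigl( 1+\frac1\ell \Bigr)^{-1} .
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $U_0$ be the sum of the terms $k^{-1}T_kD$ for which $k$ has no
  prime factor $\ell\le n^4$. Treating each $a\in A$ separately, we
  see that
  \begin{equation*}
    \|U_0-D\|_2 \le n \Bigl( 2\sum_{k>n^4} k^{-2} \Bigr)^{1/2}
    \le \frac2n .
  \end{equation*}
  The operator $1-\ell^{-1}T_\ell$ removes from $U$ the terms with
  $\ell\mid k$, and so
  \begin{equation*}
    \prod_{\ell\le n^4,\ \ell\notin\CP}
    \bigl( 1-\ell^{-1}T_\ell \bigr) \, U
    = \sum_{k\in\N(\CP)} \frac1k \, T_kU_0 .
  \end{equation*}
  The left-hand side satisfies the stated bound, by Mertens's theorem.
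  The right-hand side differs from $U_\CP$ by $O(\lambda/n)$ in $L^1$,
  and the stated bound is $\gg1$.
\end{proof}

Taking $\CP$ to be empty, we obtain the estimates
\begin{equation}
  \label{D}
  \max_{a\in A} |d_a| \le \|D\|_1 \ll \lambda^3 .
\end{equation}

A set $B$ of integers is \textbf{dissociated} if its subsets have
distinct sums. Rudin's inequality (\cite{Rudin}; see also \cite{TV},
Section~4.5) states that $\|F\|_p\ll\sqrt p\,\|F\|_2$ for $p\ge2$, if
the spectrum of $F$ is dissociated.

\begin{lemma}
  \label{model}
  There is a polynomial $f'$ of the form considered in
  Theorem~\ref{main}, with the same value of $n$, such that
  $\len(f')\le\len(f)$ and whose set $A'$ is contained in
  $[1,\exp(\lambda^{10})]$.
\end{lemma}
\begin{proof}
  Let $B=\{b_1,\dots,b_\rho\}$ be a maximal dissociated subset of $A$,
  and let $F(\theta)=\sum_{a\in B}\operatorname{sgn}(d_a)e(a\theta)$.
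  By the inequalities of H\"older and Rudin,
  \begin{equation*}
    \rho \le \langle F,D\rangle
    \le \|F\|_\lambda \, \|D\|_1^{1-1/\lambda} \,
    \|D\|_\infty^{1/\lambda} \ll (\lambda\rho)^{1/2} \lambda^3 .
  \end{equation*}
  Hence $\rho\ll\lambda^7$. Let $b=(b_1,\dots,b_\rho)$. By maximality,
  each $a\in A$ equals $v_a\cdot b$ for some
  $v_a\in\{0,\pm1\}^\rho$.

  Write $ff_-=f_+$, where $f_+$ and $f_-$ are the pure products formed
  from the factors with $d_a>0$ and $d_a<0$. Replacing $z^a$ by
  $x^{v_a}$, we lift $f_\pm$ to Laurent polynomials $\tilde f_\pm$ in
  $x=(x_1,\dots,x_\rho)$, whose exponent vectors have supremum norm at
  most $n$. Each exponent occurring in $f$ either occurs in $f_+$, or
  is the sum of a smaller exponent of $f$ and an exponent of $f_-$.
  Since $f$ has at most $\len(f)$ terms, it follows by induction that
  we may lift $f$, term by term, to a Laurent polynomial $\tilde f$
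  whose exponent vectors have norm at most $n\len(f)$.

  Let $Y=4n\len(f)$, and let $W\subset\Q^\rho$ be the subspace
  orthogonal to all $v\in\Z^\rho$ such that $\|v\|_\infty\le Y$ and
  $v\cdot b=0$. By Cramer's rule, $W$ has a basis of integer vectors
  of norm at most $(\rho Y)^\rho$. The linear forms $v_a$ and
  $v_a\pm v_c$, for $a<c$ in $A$, are nonzero on $W$, since $b\in W$,
  and there are at most $n^2$ of them. Thus, there is a combination
  $b'$ of the basis vectors, with coefficients in $\{0,\dots,n^2\}$,
  at which none of them vanishes. The integers $a'=v_a\cdot b'$ have
  distinct nonzero absolute values, bounded by $\exp(O(\lambda^9))$.

  The substitution $x_i=z^{b_i}$ annihilates
  $\tilde f\tilde f_--\tilde f_+$. Any two monomials of this Laurent
  polynomial which are identified by this substitution are also
  identified by the substitution $x_i=z^{b'_i}$. It follows that
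  $\prod_a(1-z^{a'})^{d_a}$ is the image of $\tilde f$ under the
  latter substitution, and hence a Laurent polynomial of length at
  most $\len(f)$. Replacing each $a'$ by $|a'|$ multiplies it by a
  signed power of $z$, and gives the polynomial $f'$.
\end{proof}

It suffices to prove \eqref{goal} for $f'$, so from now on, we assume
that $\max A\le\exp(\lambda^{10})$. In particular, a positive integer
not exceeding $\max A$ has at most $2\lambda^{10}$ prime factors.

\section{The major arcs}

We will use the parameters
\begin{equation*}
  \eps = \lambda^{-10} , \qquad R = \exp(\mu^3) , \qquad
  Q = \exp(\lambda/\mu^7) , \qquad
  t = \lfloor \lambda/4\mu^3 \rfloor .
\end{equation*}
Note that $R$ exceeds any fixed power of $\lambda^\mu$, and that $Q$
exceeds any fixed power of $R$.

The \textbf{mass} of an interval $I$ is
$N(I)=\sum_{a\in A\cap I}|d_a|$. For $1\le j\le t$, let
$N_j=n^{1/2}R^{2j}\le n$, and let $s_j$ be the largest integer such
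that $[s_j,\infty)$ has mass at least $N_j$. By \eqref{D},
\begin{equation}
  \label{mass}
  N_j \le N([s_j,\infty)) \le 2N_j .
\end{equation}

\begin{definition}
  The \textbf{blocks of level} $j$ are those intervals
  $[2^is_j,2^{i+1}s_j)$, $i\ge0$, which meet $A$. A block of level $j$
  is \textbf{heavy} if its mass is at least $N_j/R$, and
  \textbf{light} otherwise.
\end{definition}

There are at most $2\lambda^{10}$ blocks of each level. In analysing
the heavy blocks, we use the following results, in which $S$ is a
finite nonempty set of integers and $K\ge2$.
\begin{enumerate}[a)]
\item The Balog-Szemer\'edi-Gowers theorem (\cite{TV}, Section~2.5):
  if the equation $a_1+a_2=a_3+a_4$ has at least $|S|^3/K$ solutions
  in $S$, there is a subset $S'\subset S$ with $|S'|\ge K^{-O(1)}|S|$
  and $|S'+S'|\le K^{O(1)}|S'|$.
\item The Pl\"unnecke-Ruzsa inequality (\cite{TV}, Section~6.5): if
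  $|S+S|\le K|S|$, then $|3S-2S|\le K^5|S|$.
\item Sanders's theorem (\cite{Sanders}, Theorem~1.1): if
  $|S+S|\le K|S|$, then $2S-2S$ contains a proper progression
  $\{\sum_il_iu_i : |l_i|\le X_i\}$ of rank $O((\log K)^6)$ with at
  least $\exp(-O((\log K)^7))|S|$ elements.
\item The large sieve (\cite{MV1}, Theorem~1): if the points
  $\beta_r\in\T$ are at mutual distance at least $1/X$, then
  \begin{equation*}
    \sum_r \Bigl| \sum_{i=1}^X c_i \, e(i\beta_r) \Bigr|^2
    \le 2X \sum_{i=1}^X |c_i|^2 .
  \end{equation*}
\end{enumerate}

\begin{proposition}
  \label{arcs}
  Let $I=[\sigma,2\sigma)$ be a heavy block. There is a trigonometric
  polynomial $g_I$ with spectrum in $I$ such that
  \begin{equation*}
    \|g_I\|_\infty \le 1 , \qquad
    \|g_I\|_2^2 \le \lambda^{O(1)}/N(I) , \qquad
    \langle g_I,D\rangle \ge 1 .
  \end{equation*}
  Furthermore, there is a set $\CT_I$ of at most $\lambda^{O(1)}$
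  positive integers $\tau\le Q^{-400}\sigma$ such that
  $|g_I(\theta)|\le\eps$ unless $\dist{\tau\theta}\le Q^{-400}$ for
  some $\tau\in\CT_I$.
\end{proposition}
\begin{proof}
  The polynomial $D_I=\sum_{a\in A\cap I}d_ae(a\theta)$ is the
  convolution of $D$ with a modulated Dirichlet kernel, whose
  $L^1$-norm is $O(\lambda^{10})$. Hence $\|D_I\|_1\ll\lambda^{13}$.
  H\"older's inequality gives
  \begin{equation*}
    |A\cap I|^3 \le \|D_I\|_2^6 \le \|D_I\|_1^2 \, \|D_I\|_4^4 .
  \end{equation*}
  By \eqref{D}, we may therefore apply a) to $A\cap I$, with
  $K=\lambda^{O(1)}$. We obtain a set $S\subset A\cap I$ with
  $|S|\ge\lambda^{-O(1)}N(I)$ and $|S+S|\le\lambda^{O(1)}|S|$. Let
  $c(a)$ be the sign of $d_a$ if $a\in S$, and $0$ otherwise. The
  polynomial
  \begin{equation*}
    g_I(\theta) = \frac1{|S|} \sum_a c(a) \, e(a\theta)
  \end{equation*}
  satisfies the first three inequalities.

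  Since $N(I)\ge n^{1/2}$, the progression supplied by c) has rank
  $O(\mu^6)$ and at least $n^{1/3}$ elements. Considering its longest
  side, we see that $2S-2S$ contains a progression
  $P=\{u,2u,\dots,Xu\}$ with $u\ge1$ and $X=\lceil Q^{900}\rceil$. In
  particular, $Xu\le4\sigma$, and by b),
  $|S-P|\le\lambda^{O(1)}|S|$. We have
  \begin{equation*}
    g_I(\theta) = \frac1{X|S|} \sum_{x\in S-P} e(x\theta)
    \sum_{i=1}^X c(x+iu) \, e(iu\theta) .
  \end{equation*}
  If $\theta_r$ are points such that the $u\theta_r$ are at mutual
  distance at least $1/X$, the Cauchy-Schwarz inequality and d) give
  \begin{equation*}
    \sum_r |g_I(\theta_r)|^2
    \le \frac{|S-P|}{X^2|S|^2} \cdot 2X \cdot X|S|
    \le \lambda^{O(1)} .
  \end{equation*}
  It follows that the set $\{u\theta : |g_I(\theta)|>\eps\}$ is
  covered by $\lambda^{O(1)}$ arcs of radius $1/X$.

  For the centre $\beta$ of each of these arcs, Dirichlet's theorem
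  gives a positive integer $v\le Q^{450}$ with
  $\dist{v\beta}\le Q^{-450}$. Let $\CT_I$ consist of the resulting
  integers $\tau=vu\le4Q^{-450}\sigma$. If $u\theta$ lies in the arc
  with centre $\beta$, then $\dist{\tau\theta}\le2Q^{-450}$.
\end{proof}

Let $\CT$ be the union of the sets $\CT_I$, over the heavy blocks of
all levels. Its cardinality is at most $\Theta=\lambda^{C_0}$, where
$C_0\ge1$ is an absolute constant. The set of \textbf{major arcs} is
\begin{equation*}
  \FM = \{ \theta\in\T : \text{$\dist{\tau\theta}\le Q^{-400}$ for
    some $\tau\in\CT$} \} .
\end{equation*}

Let $y_0=\Theta\lambda^{20}$ and $y=Q^{1/(10\mu)}$. From now on, $\CP$
is the set of primes in $(y_0,y]$ which divide no element of $\CT$. At
most $2\Theta\lambda^{10}$ primes of this interval are excluded, and
the sum of their reciprocals is $o(1)$. Hence
\begin{equation}
  \label{product}
  \prod_{\ell\in\CP,\ \ell>x} \Bigl( 1+\frac1\ell \Bigr)
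  \gg \frac{\log y}{\log x} \gg \frac{\lambda}{\mu^8\log x} ,
  \qquad y_0\le x\le y .
\end{equation}
Taking $x=y_0$ and applying Lemma~\ref{sieve}, we see that
\begin{equation}
  \label{UP}
  \|U_\CP\|_1 \ll \mu^9M .
\end{equation}

For $\ell\in\CP$, let $\CB_\ell$ be the set of $\theta\in\T$ such that
$\dist{v\tau\theta}\le Q^{-5}$ for some $\tau\in\CT$ and some positive
integer $v\le Q$ not divisible by $\ell$. For $k\in\N(\CP)$, let
$\CB_k=\bigcup_{\ell\mid k}\CB_\ell$.

\begin{lemma}
  \label{branch}
  Each coset of $\ell^{-1}\Z/\Z$ in $\T$ contains at most $\Theta$
  points of $\CB_\ell$, and
  \begin{equation*}
    \sum_{k\in\N(\CP)} \frac1k \int_{\CB_k} |T_kD| \ll \lambda^{-16} .
  \end{equation*}
\end{lemma}
\begin{proof}
  Suppose that $\theta$ and $\theta'$ lie in the same coset, and
  satisfy the defining condition of $\CB_\ell$ with the same $\tau$,
  and with multipliers $v$ and $v'$. Then
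  $\dist{vv'\tau(\theta-\theta')}\le2Q^{-4}<1/\ell$. Since $\ell$ does
  not divide $vv'\tau$, it follows that $\theta=\theta'$. This proves
  the first assertion.

  If $\ell\mid k$, then $T_kD$ is constant on these cosets, and so
  $\int_{\CB_\ell}|T_kD|\le\Theta\|D\|_1/\ell$. By \eqref{Mertens},
  the sum is $\ll\lambda\Theta\|D\|_1\sum_{\ell>y_0}\ell^{-2}$, which
  is $\ll\lambda^{-16}$ by \eqref{D}.
\end{proof}

Since $\FM\subset\CB_k$ for every $k>1$ in $\N(\CP)$, this lemma and
\eqref{UP} have the following consequence.

\begin{corollary}
  \label{major}
  We have $\int_\FM|D|\ll\mu^9M$.
\end{corollary}

\section{The McGehee-Pigno-Smith construction}

If $w$ is a nonnegative trigonometric polynomial, let
\begin{equation*}
  w^+(\theta) = \widehat w(0) + 2\sum_{r>0} \widehat w(r)\,e(r\theta) .
\end{equation*}
This is a polynomial in $e(\theta)$ whose real part equals $w$ on the
unit circle, and hence is nonnegative on the unit disc. It follows
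that $1/(1+w^+)$ has spectrum in $[0,\infty)$, and that
\begin{equation}
  \label{damp}
  \Bigl| \frac1{1+w^+} \Bigr| \le \frac1{1+w} , \qquad
  \Bigl| \frac{w^+}{1+w^+} \Bigr| \le \min(1,|w^+|) , \qquad
  \|w^+\|_2 \le 2\|w\|_2 .
\end{equation}
The idea of McGehee, Pigno and Smith~\cite{MPS} is that multiplication
by an analytic function of this kind makes a function small where $w$
is large, without extending its spectrum downwards.

Let $p=2\lceil\mu^3\rceil$. Call a sequence of blocks
\textbf{separated} if the left endpoint of each block after the first
exceeds $p$ times the right endpoint of its predecessor. The following
lemma is proved in the same way as the standard moment inequality for
martingales.

\begin{lemma}
  \label{moment}
  If $g_1,\dots,g_m$ have spectra in a separated sequence of blocks,
  and $\|g_i\|_{2p}\le\gamma$ for all $i$, then
  $\|g_1+\dots+g_m\|_{2p}\le3p\sqrt m\,\gamma$.
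\end{lemma}
\begin{proof}
  For complex numbers $a$ and $b$, expansion of
  $(a+b)^p(\bar a+\bar b)^p$ shows that
  \begin{equation*}
    |a+b|^{2p} \le |a|^{2p} + 2p\,|a|^{2p-2}\re(\bar ab)
    + 2p^2|b|^2(|a|+|b|)^{2p-2} .
  \end{equation*}
  Take $a=g_1+\dots+g_{i-1}$ and $b=g_i$, and integrate. The function
  $|a|^{2p-2}\bar ab$ has positive spectrum, so the middle term
  contributes nothing. If $X$ is the largest of the $L^{2p}$-norms of
  the partial sums, H\"older's inequality gives
  \begin{equation*}
    X^{2p} \le 2mp^2\gamma^2 (X+\gamma)^{2p-2} .
  \end{equation*}
  If $X>2p\gamma$, then $(X+\gamma)^{2p-2}\le3X^{2p-2}$, and
  $X^2\le6mp^2\gamma^2$. In either case, $X\le3p\sqrt m\,\gamma$.
\end{proof}

Let $J\subset\{1,\dots,t\}$ be a set of levels, let $1\le m\le\lambda$,
and suppose that for each $j\in J$, we are given a separated sequence
$I_{j,1},\dots,I_{j,m}$ of heavy blocks of level $j$. Define
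\begin{equation}
  \label{h}
  F_j = \frac1{\sqrt m} \sum_{r=1}^m g_{I_{j,r}} , \qquad
  w_j = \Bigl| \frac{F_j}{6p} \Bigr|^p
  + \lambda^4 \sum_{i\in J,\ i>j} |F_i|^2 , \qquad
  h_j = \frac{F_j}{1+w_j^+} .
\end{equation}
Since $p$ is even, $w_j$ is a trigonometric polynomial.

\begin{proposition}
  \label{MPS}
  The functions $h_j$ satisfy
  \begin{equation*}
    |h_j| \le |F_j| , \qquad \sum_{j\in J} |h_j| \ll \mu^3 , \qquad
    \re\langle h_j,D\rangle \ge \sqrt m - o(1) .
  \end{equation*}
\end{proposition}
\begin{proof}
  By \eqref{damp}, we have $|h_j|\le|F_j|/(1+w_j)$, and in particular,
  $|h_j|\le\min(|F_j|,6p)$. Fix $\theta$. If $|F_j(\theta)|<1/t$ for
  all $j$, then $\sum_j|h_j(\theta)|\le1$. Otherwise, let $i$ be the
  largest level in $J$ with $|F_i(\theta)|\ge1/t$. The levels $j>i$
  contribute at most $1$ to the sum, the level $i$ at most $6p$, and
  the levels $j<i$ at most $t^3\sqrt m/\lambda^4\le1$.

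  For a heavy block $I$ of level $j$, we have
  $\|g_I\|_{2p}^{2p}\le\|g_I\|_2^2\le\lambda^{O(1)}R/N_j$. Since
  $4^{-p}\le R^{-2}$, Lemma~\ref{moment} gives
  \begin{equation*}
    \int_\T \Bigl| \frac{F_j}{6p} \Bigr|^{2p}
    \le \frac{\lambda^{O(1)}}{RN_j} .
  \end{equation*}
  If $i>j$, the same bound holds for
  $\int_\T|F_i|^4\le m\|F_i\|_2^2$, because $N_i\ge R^2N_j$. Hence, by
  \eqref{damp},
  \begin{equation*}
    \|F_j-h_j\|_2 \le 2\sqrt m\,\|w_j\|_2
    \le \lambda^{O(1)} (RN_j)^{-1/2} .
  \end{equation*}
  The spectrum of $F_j-h_j$ lies in $[s_j,\infty)$, and
  $\sum_{a\ge s_j}d_a^2\ll\lambda^3N_j$, by \eqref{D} and
  \eqref{mass}. It follows from \eqref{pairing} that
  $\langle F_j-h_j,D\rangle=o(1)$. Finally,
  $\langle F_j,D\rangle\ge\sqrt m$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $m_0=\lceil\lambda^{2/3}\rceil$. Call a level
\textbf{concentrated} if it has fewer than $m_0\mu$ heavy blocks.

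Suppose first that at least half of the levels are not concentrated,
and let $J$ be the set of these levels. For each $j\in J$, we obtain a
separated sequence of $m_0$ heavy blocks by taking every
$\lfloor\mu\rfloor$th heavy block, since $2^{\lfloor\mu\rfloor-1}>p$.
Apply Proposition~\ref{MPS} with $m=m_0$. Outside $\FM$, we have
$\sum_j|h_j|\le t\sqrt{m_0}\,\eps$. Thus, Corollary~\ref{major} and
\eqref{D} give
\begin{equation*}
  t\sqrt{m_0} \ll \sum_{j\in J} \re\langle h_j,D\rangle
  \ll \mu^3 \int_\FM |D| + t\sqrt{m_0}\,\eps\,\|D\|_1
  \ll \mu^{12}M .
\end{equation*}
Hence $M\gg\lambda^{4/3}\mu^{-15}$, which proves \eqref{goal} in this
case.

For the remainder of this section, we assume instead that the set $J$
of concentrated levels has at least $t/2$ elements. For $j\in J$, let
$I_j=[\sigma_j,2\sigma_j)$ be a block of level $j$ of greatest mass,
and let $g_j=g_{I_j}$. We have $N(I_j)\ge N_j/(2\lambda^{10})$. If
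$i>j$, then $N(I_i)>2N_j$, and so $\sigma_i<s_j\le\sigma_j$ by
\eqref{mass}. Let $h_j$ be the functions \eqref{h} formed with $m=1$
and $F_j=g_j$. We begin by approximating them by polynomials of small
$L^1$-norm.

We use two facts of approximation theory (see \cite{DL}, Chapters~4
and~7). Bernstein's inequality states that a trigonometric polynomial
$F$ of degree at most $X$ satisfies $\|F'\|_r\le2\pi X\|F\|_r$ for
$1\le r\le\infty$. The Jackson kernel of degree at most $X\ge1$ is
nonnegative, has integral $1$, and convolution with it changes a
function with Lipschitz constant $K$ by $O(K/X)$ in the supremum norm.

\begin{lemma}
  \label{phi}
  There are an absolute constant $C_1$ and trigonometric polynomials
  $\phi_j$, $j\in J$, with spectrum in
  $[\sigma_j,\lambda^{C_1}\sigma_j]$, such that
  \begin{equation*}
    |\phi_j| \le 1 , \qquad |\phi_j-h_j| \le 2\eps , \qquad
    \|\phi_j\|_1 \le \lambda^{O(1)}/N_j .
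  \end{equation*}
\end{lemma}
\begin{proof}
  Let $G=\eps^{-2}(|g_j|^2)^+$ and $h=h_jG/(1+G)$. The spectrum of $h$
  lies in $[\sigma_j,\infty)$. By \eqref{damp}, we have $|h|\le1$,
  \begin{equation*}
    |h-h_j| \le \frac{|g_j|}{1+\eps^{-2}|g_j|^2} \le \eps , \qquad
    \|h\|_1 \le \|g_j\|_2\|G\|_2 \le 2\eps^{-2}\|g_j\|_2^2
    \le \frac{\lambda^{O(1)}}{N_j} .
  \end{equation*}
  The polynomials $g_j$, $w_j^+$ and $G$ have degree at most
  $p\sigma_j$, and the sum of the absolute values of the coefficients
  of each is at most $\lambda^{O(1)}$. Thus, $h$ has Lipschitz
  constant at most $\lambda^{O(1)}\sigma_j$. We take $\phi_j$ to be
  its convolution with the Jackson kernel of degree at most
  $\lambda^{C_1}\sigma_j$, for $C_1$ sufficiently large.
\end{proof}

We will pair $U_\CP$ with a sum of modifications of the dilates
$T_q\phi_j$. The next definition selects the values of $q$ to be used.
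Let $y_1=\exp(m_0\mu^3)$, so that $y_0<y_1<y$.

\begin{definition}
  An integer $q\ge1$ is \textbf{admissible} for $j\in J$ if it is a
  product of at most $10\mu$ distinct primes of $\CP$, all greater
  than $y_1$, and for each divisor $r>1$ of $q$, the interval
  $[r\sigma_j/2,2\lambda^{C_1}r\sigma_j]$ meets no heavy block of
  level $j$.
\end{definition}

An admissible integer satisfies $q\le y^{10\mu}=Q$. In what follows,
sums over $(j,q)$ range over the pairs for which $j\in J$ and $q$ is
admissible for $j$. There are at most $tQ$ such pairs.

\begin{lemma}
  \label{admissible}
  We have $\sum_{(j,q)}1/q\gg\lambda^{4/3}\mu^{-14}$.
\end{lemma}
\begin{proof}
  Fix $j$. Choose a random squarefree integer $q$ by including each
  prime $\ell>y_1$ of $\CP$ independently, with probability
  $1/(\ell+1)$. Each value $q$ is taken with probability $1/(qZ)$,
  where, by \eqref{product},
  \begin{equation*}
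    Z = \prod_{\ell\in\CP,\ \ell>y_1} \Bigl( 1+\frac1\ell \Bigr)
    \gg \lambda^{1/3}\mu^{-11} .
  \end{equation*}
  The expected number of prime factors of $q$ is at most $\mu+O(1)$,
  so there are more than $10\mu$ of them with probability at most
  $1/5$.

  Since $j$ is concentrated, the integers $r$ for which
  $[r\sigma_j/2,2\lambda^{C_1}r\sigma_j]$ meets a heavy block of level
  $j$ lie in $O(m_0\mu^2)$ intervals of the form $[x,2x]$. For
  $x\ge y_1$, the number of integers up to $x$ with no prime factor
  $\ell\le y_1$ is $O(x/\log y_1)$, by the upper bound sieve
  (\cite{MV2}, Section~3.2). An integer $r>1$ which divides $q$ with
  positive probability has no such prime factor, and this probability
  is at most $1/r$. Thus, $q$ has a divisor $r>1$ in one of the above
  intervals with probability $O(m_0\mu^2/\log y_1)=o(1)$.

  It follows that the sum of $1/q$ over the integers admissible for
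  $j$ is at least $Z/2$. Now sum over $j\in J$.
\end{proof}

The peaks of the functions $T_q\phi_j$ overlap, and we need cutoff
functions to separate them. Let $\CV$ be a set of positive integers
not exceeding $Y\ge1$, and let $0<\delta<1/2$. Convolving a piecewise
linear function of $\min_{v\in\CV}\dist{v\theta}$ with a Jackson
kernel, we obtain a trigonometric polynomial $\chi$ of degree
$O(Q^{10}Y/\delta)$, with $0\le\chi\le1$, such that
\begin{align*}
  \chi(\theta) &\ge 1-Q^{-10} &&
  \text{if $\dist{v\theta}\le\delta/2$ for some $v\in\CV$,} \\
  \chi(\theta) &\le Q^{-10} &&
  \text{if $\dist{v\theta}\ge\delta$ for all $v\in\CV$.}
\end{align*}
We call $\chi$ a \textbf{cutoff} for $(\CV,\delta)$.

Let $\chi_j$ be a cutoff for $(\CT_{I_j},Q^{-200})$. By
Proposition~\ref{arcs} and Lemma~\ref{phi},
\begin{equation}
  \label{chi}
  |(1-\chi_j)\phi_j| \le 3\eps .
\end{equation}

Call $\tau\in\CT$ \textbf{coarse} for $j$ if $\tau\le Q^{-50}\sigma_j$,
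and \textbf{fine} for $j$ otherwise. For $\ell\in\CP$, let
$\beta_{j,\ell}$ be a cutoff for $(\CV,Q^{-5})$, where $\CV$ consists
of the products $v\tau$ with $\tau$ coarse for $j$, $1\le v\le Q$ and
$\ell\nmid v$. The polynomials $\chi_j$ and $\beta_{j,\ell}$ have
degree at most $\sigma_j/Q$. Since $\beta_{j,\ell}\le Q^{-10}$ outside
$\CB_\ell$, Lemma~\ref{branch} shows that
\begin{equation}
  \label{beta}
  \frac1\ell \sum_{i=1}^\ell \beta_{j,\ell}(\theta+i/\ell)
  \le \frac{2\Theta}\ell .
\end{equation}

The cutoffs associated to the fine elements of $\CT$ would have too
large a degree. In their place, we use the function
\begin{equation*}
  \Gamma_j(\theta) = \sum_{\text{$\tau$ fine for $j$}} \
  \sum_{1\le v\le Q} \gamma(v\tau\theta) , \qquad
  \gamma(\theta) = \frac{Q^{-190}}{1-(1-Q^{-200})\,e(\theta)} .
\end{equation*}
It extends holomorphically to the closed unit disc, with nonnegative
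real part, so that $1/(1+\Gamma_j)$ is bounded by $1$ and has spectrum
in $[0,\infty)$. If $\dist{\theta}\le Q^{-200}$, then
$\re\gamma(\theta)\gg Q^{10}$, while $\|\gamma\|_1\ll Q^{-190}\log Q$.

\begin{lemma}
  \label{fine}
  Let $k\ge1$, and let $\psi$ be a trigonometric polynomial with
  spectrum in $[ks_j,Q^2\sigma_j]$ such that
  $\|\psi\|_1\le\|\phi_j\|_1$. Then
  \begin{equation*}
    \Bigl| \Bigl\langle \psi-\frac\psi{1+\Gamma_j} , T_kD
    \Bigr\rangle \Bigr| \le Q^{-100} .
  \end{equation*}
\end{lemma}
\begin{proof}
  Divide $\T$ into $X=\lceil Q^2\sigma_j\rceil$ equal arcs $\alpha$.
  The mean of $|\gamma(v\tau\theta)|$ on each arc is at most
  $(1+X/(v\tau))\|\gamma\|_1$. If $\tau$ is fine, then
  $X/\tau\le2Q^{52}$, and so the mean of $|\Gamma_j|$ on each arc is
  at most $Q^{-130}$. By Bernstein's inequality,
  \begin{equation*}
    \frac1X \sum_\alpha \max_\alpha |\psi|
    \le \|\psi\|_1 + \frac1X \|\psi'\|_1 \le 8\|\psi\|_1 .
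  \end{equation*}
  Hence the function $\psi\Gamma_j/(1+\Gamma_j)$ has $L^1$-norm at
  most $Q^{-130}\lambda^{O(1)}/N_j$, and this bounds each of its
  Fourier coefficients. Its spectrum lies in $[ks_j,\infty)$, so the
  lemma follows from \eqref{pairing} and \eqref{mass}.
\end{proof}

Our test functions are
\begin{equation*}
  \Phi_{j,q} = \frac{\Psi_{j,q}}{1+\Gamma_j} , \qquad
  \Psi_{j,q}(\theta) = \chi_j(q\theta)\,\phi_j(q\theta)
  \prod_{\ell\mid q} \Bigl( 1-\beta_{j,\ell}\bigl(
  (q/\ell)\theta \bigr) \Bigr) .
\end{equation*}

\begin{lemma}
  \label{bounded}
  We have $\sum_{(j,q)}|\Phi_{j,q}|\ll\mu^3$. If $\ell\in\CP$ does not
  divide $q$, then $|\Phi_{j,q}|\le Q^{-10}$ outside $\CB_\ell$.
\end{lemma}
\begin{proof}
  Fix $\theta$, and let $V(\theta)$ be the set of positive integers
  $v\le Q$ such that $\dist{v\tau\theta}\le Q^{-200}$ for some
  $\tau\in\CT$. If $q\notin V(\theta)$, then
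  $|\Phi_{j,q}(\theta)|\le\chi_j(q\theta)\le Q^{-10}$. This proves the
  second assertion.

  Suppose that $q$ fails to divide some $v\in V(\theta)$, and choose
  $\tau$ with $\dist{v\tau\theta}\le Q^{-200}$. Since $q$ is
  squarefree, it has a prime factor $\ell$ which does not divide $v$.
  If $\tau$ is coarse for $j$, then
  $\beta_{j,\ell}((q/\ell)\theta)\ge1-Q^{-10}$, because
  $\dist{v\tau(q/\ell)\theta}\le Q^{-199}$. If $\tau$ is fine for $j$,
  then $\re\Gamma_j(\theta)\gg Q^{10}$. In both cases,
  $|\Phi_{j,q}(\theta)|\ll Q^{-10}$.

  There is at most one element $q$ of $V(\theta)$ which divides all of
  its elements. For this value of $q$, Proposition~\ref{MPS} and
  Lemma~\ref{phi} give $\sum_j|\phi_j(q\theta)|\ll\mu^3$. The other
  pairs contribute $O(tQ^{-9})$.
\end{proof}

\begin{lemma}
  \label{test}
  We have
  \begin{equation*}
    \sum_{(j,q)} \re\langle\Phi_{j,q},U_\CP\rangle
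    \ge \frac12 \sum_{(j,q)} \frac1q - o(1) .
  \end{equation*}
\end{lemma}
\begin{proof}
  We must estimate the sum of the terms
  $k^{-1}\langle\Phi_{j,q},T_kD\rangle$, over all pairs $(j,q)$ and
  all $k\in\N(\CP)$. We divide these terms into three classes.

  \emph{The terms with $k=q$.} By \eqref{beta} and \eqref{D},
  \begin{equation*}
    \sum_{\ell\mid q} \int_\T \beta_{j,\ell}((q/\ell)\theta) \,
    |D(q\theta)| \, d\theta
    = \sum_{\ell\mid q} \int_\T \beta_{j,\ell}\,|T_\ell D|
    \le \frac{20\mu\Theta}{y_0} \|D\|_1 = o(1) .
  \end{equation*}
  Together with \eqref{chi}, this allows us to remove the cutoffs from
  $\Phi_{j,q}$, at a cost of $o(1)$. Applying Lemma~\ref{fine} with
  $\psi=T_q\phi_j$, we obtain
  \begin{equation*}
    \langle\Phi_{j,q},T_qD\rangle
    = \Bigl\langle \frac{T_q\phi_j}{1+\Gamma_j} , T_qD \Bigr\rangle
    + o(1) = \langle\phi_j,D\rangle + o(1)
    = \langle h_j,D\rangle + o(1) .
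  \end{equation*}
  By Proposition~\ref{MPS}, the real part is at least $1/2$. It
  remains to show that the other two classes contribute $o(1)$ in
  total.

  \emph{The terms with $k\nmid q$.} The sum of $1/k$ over those
  $k\in\N(\CP)$ which are not squarefree is $O(\lambda/y_0)$. By
  Lemma~\ref{bounded} and \eqref{D}, these values of $k$ contribute
  $o(1)$. If $k$ is squarefree and does not divide $q$, then it has a
  prime factor which does not divide $q$. Thus, by
  Lemma~\ref{bounded},
  \begin{equation*}
    \sum_{(j,q),\ k\nmid q} |\langle\Phi_{j,q},T_kD\rangle|
    \ll \mu^3 \int_{\CB_k} |T_kD| + tQ^{-9}\|D\|_1 .
  \end{equation*}
  On dividing by $k$ and summing, we obtain $o(1)$, by
  Lemma~\ref{branch} and \eqref{Mertens}.

  \emph{The terms with $k\mid q$ and $k<q$.} Expanding the product in
  the definition of $\Psi_{j,q}$, we have
  \begin{equation*}
    \Psi_{j,q} = \sum_{w\mid q} \pm\,T_{q/w}\psi_{j,w} , \qquad
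    \psi_{j,w}(\theta) = \chi_j(w\theta)\,\phi_j(w\theta)
    \prod_{\ell\mid w} \beta_{j,\ell}((w/\ell)\theta) .
  \end{equation*}
  Each summand has spectrum in
  $[q\sigma_j/2,2\lambda^{C_1}q\sigma_j]$, since it involves at most
  $10\mu+1$ cutoffs, each of degree at most $q\sigma_j/Q$ in $\theta$.
  This interval is contained in $[ks_j,Q^2\sigma_j]$. Thus,
  Lemma~\ref{fine} allows us to replace $\Phi_{j,q}$ by $\Psi_{j,q}$,
  at a total cost of at most $tQ^{-98}$.

  Average $|\psi_{j,w}|$ over the translations of $\theta$ by
  $\sum_{\ell\mid w}i_\ell/\ell$, where $i_\ell\in\Z/\ell$. Such a
  translation fixes $w\theta$, and translates $(w/\ell)\theta$ by
  $(w/\ell)i_\ell/\ell$. Since $w/\ell$ is prime to $\ell$, the
  average factors into the averages \eqref{beta}, and so
  \begin{equation}
    \label{psi}
    \|\psi_{j,w}\|_1 \le \|\phi_j\|_1 \prod_{\ell\mid w}
    \frac{2\Theta}\ell \le \frac{\lambda^{O(\mu)}}{wN_j} .
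  \end{equation}

  Suppose that $a\in A$, and that $ka$ lies in the spectrum of
  $T_{q/w}\psi_{j,w}$. Then $a$ lies in the interval
  $[r\sigma_j/2,2\lambda^{C_1}r\sigma_j]$, where $r=q/k>1$. Since $q$
  is admissible, $a$ lies in a light block of level $j$. Furthermore,
  $q/w$ divides $ka$, and hence $v=q/\lcm(k,w)$ divides $a$. The
  integer $v$ is a product of at most $10\mu$ of the at most
  $2\lambda^{10}$ prime factors of $a$. Therefore, when $k$, $w$ and
  $a$ are given, there are at most $\lambda^{O(\mu)}$ possibilities
  for $q$.

  The light blocks of level $j$ have total mass at most
  $2\lambda^{10}N_j/R$. By \eqref{pairing}, \eqref{psi} and
  \eqref{Mertens}, we conclude that
  \begin{equation*}
    \sum_{(j,q)} \ \sum_{k\mid q,\ k<q} \frac1k \,
    |\langle\Psi_{j,q},T_kD\rangle|
    \le \sum_{j\in J} \ \sum_{k,w\in\N(\CP)}
    \frac{\lambda^{O(\mu)}}{kwN_j} \cdot \frac{N_j}R
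    \le \frac{\lambda^{O(\mu)}}R = o(1) .
    \qedhere
  \end{equation*}
\end{proof}

Lemmas~\ref{admissible}, \ref{bounded} and~\ref{test}, together with
\eqref{UP}, show that
\begin{equation*}
  \lambda^{4/3}\mu^{-14}
  \ll \sum_{(j,q)} \re\langle\Phi_{j,q},U_\CP\rangle
  \ll \mu^3\|U_\CP\|_1 \ll \mu^{12}M .
\end{equation*}
This is \eqref{goal}. The proofs of Theorems~\ref{main} and~\ref{Lie}
are complete.

\section{Generalization to Sullivan algebras}

The Chevalley-Eilenberg complex of a nilpotent Lie algebra over $\Q$
is a minimal Sullivan algebra generated in degree $1$. In this
section, we consider minimal Sullivan algebras $(\Sym V,d)$ whose
generators have arbitrary positive degrees. Such an algebra is
\textbf{elliptic} if both $V$ and $H^*(\Sym V,d)$ are
finite-dimensional. It has \textbf{positive weights} if there is a
decomposition of graded vector spaces $V=\bigoplus_{a\ge1}V_a$ such
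that $d$ preserves the induced weight grading of $\Sym V$.

\begin{theorem}
  \label{Sullivan}
  Let $(\Sym V,d)$ be an elliptic Sullivan algebra with positive
  weights, and let
  \begin{equation*}
    n = \sum_{a\ge1} \bigl| \dim V_a^{\mathrm{odd}}
    - \dim V_a^{\mathrm{even}} \bigr| .
  \end{equation*}
  If $n\ge n_0$, then $\dim H^*(\Sym V,d)\ge E(n)$.
\end{theorem}
\begin{proof}
  Let $d_a=\dim V_a^{\mathrm{odd}}-\dim V_a^{\mathrm{even}}$. The
  component of $\Sym V$ of each weight is a finite-dimensional
  complex, and the generating function of the Euler characteristics of
  these complexes is $\prod_a(1-z^a)^{d_a}$. By ellipticity, this is a
  polynomial, of length at most $\dim H^*(\Sym V,d)$. Now apply
  Theorem~\ref{main}.
\end{proof}

Hilali conjectured that a simply connected rationally elliptic space
$X$ satisfies
\begin{equation*}
  \dim \pi_*(X)\otimes\Q \le \dim H^*(X,\Q) .
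\end{equation*}
This is known for hyperelliptic spaces~\cite{FFMM} and for two-stage
spaces~\cite{Amann}, among other cases; see \cite{Yokura} for a
survey. Let
\begin{equation*}
  \chi_\pi(X) = \sum_i (-1)^i \dim \pi_i(X)\otimes\Q .
\end{equation*}
If the minimal model of $X$ has positive weights, then the integer $n$
of Theorem~\ref{Sullivan} is at least $|\chi_\pi(X)|$. This gives the
following corollary.

\begin{corollary}
  For every $\delta>0$, there is an integer $N_\delta$ such that
  Hilali's inequality holds for every simply connected rationally
  elliptic space $X$ whose minimal model has positive weights, and for
  which
  \begin{equation*}
    N = \dim\pi_*(X)\otimes\Q \ge N_\delta , \qquad
    |\chi_\pi(X)| \ge \exp\bigl( (\log N)^{3/4+\delta} \bigr) .
  \end{equation*}
\end{corollary}

The method does not reach the full conjecture, even for spaces with
positive weights: an odd and an even generator of the same weight
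cancel in the Euler characteristic.

\end{document}
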